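\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_1}

\title{Eigenfunctions of a rectangle pinned on a Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

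\begin{document}
\maketitle

\begin{abstract}
We construct a bounded planar domain whose Dirichlet eigenfunctions converge to Berry's Gaussian wave along a subsequence of density one, and whose eigenvalues have GOE local statistics. No potential or noise is added, and the same domain works at all high energies.
\end{abstract}

\tableofcontents

\section{Introduction}

Two predictions describe the Laplacian of an irregular planar domain at high energy. According to Berry \cite{Berry}, an eigenfunction seen from a random point looks like a Gaussian wave. According to Bohigas, Giannoni and Schmit \cite{BGS}, the eigenvalues are spaced like those of a large GOE matrix. Both predictions concern one fixed operator.

M\'esz\'aros and Vir\'ag \cite{MV} produced Gaussian waves in a regular geometry by adding a GUE matrix to the discrete torus, and found how much noise this takes. Their noise is a dense matrix, sampled anew at each size. They suggested that an irregular enough shape should have the same effect by itself.

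\begin{question}
Is there a bounded planar domain whose Dirichlet Laplacian has Gaussian eigenfunctions and GOE eigenvalues?
\end{question}

We show that there is. The statement uses three objects.

\medskip
{\bf The Gaussian wave.} This is the smooth, centered, real Gaussian field $Z$ on $\R^2$ with covariance $\E Z(s)Z(t)=J_0(|s-t|)$. It solves $\Delta Z+Z=0$.

{\bf The $\Sine$ process.} This is the limit of the GOE eigenvalues in the bulk, scaled to have intensity one. It is a simple point process, determined by its correlation functions.

{\bf The pinned rectangle.} For $a\in[2,2\pi]$ let $R=(0,a)\times(0,4\pi/a)$. The area $4\pi$ makes the mean eigenvalue spacing equal to one. Fix $\tau\ge50$ and put $\beta=2.005$, $q=2^{1/\beta}$. To each binary word $u$ of length $n\ge0$ attach a scale $r_u$ and a vector $Y_u$, all independent. Here $\log(1/r_u)$ is uniform on $[\tau q^n,\tau q^{n+1/2}]$, and $Y_u$ has a fixed smooth density supported in the disc $\D(0,1/2)$. Let $y_\emptyset$ be the center of $R$, and set
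\[
y_{u0}=y_u+r_u\big((1,0)+Y_{u0}\big),\qquad y_{u1}=y_u+r_u\big((-1,0)+Y_{u1}\big),
\]
\[
F=\bigcap_{n}\bigcup_{|u|=n}\overline{\D}(y_u,2r_u),\qquad \Omega=R\setminus F .
\]
Then $F$ is a Cantor set of diameter at most $4e^{-\tau}$, and $\Omega$ is open and connected. Since $O(\log^\beta(1/r))$ discs of radius $r$ cover $F$, it has dimension zero. Let $H_\Omega$ be the Dirichlet Laplacian of $\Omega$. Denote its eigenvalues by $\lambda_1\le\lambda_2\le\cdots$, and let $\psi_1,\psi_2,\dots$ be real orthogonal eigenfunctions with mean square one.

\begin{theorem}\label{t:main}
For almost every $a$, the domain $\Omega$ almost surely has the following properties.
\begin{itemize}
\item Let $x$ be uniform in $\Omega$. As $\alpha\to\infty$ along a set of density one, the field $t\mapsto\psi_\alpha(x+t/\sqrt{\lambda_\alpha})$ converges in law to $Z$, in the $C^\infty$ topology on compact sets.
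\item Let $E$ be uniform in $[0,T]$. As $T\to\infty$, the point process $\sum_\alpha\delta_{\lambda_\alpha-E}$ converges in law to $\Sine$. The empirical distribution of the gaps $\lambda_{\alpha+1}-\lambda_\alpha$ converges to the GOE gap distribution.
\end{itemize}
\end{theorem}

\begin{remark}
The domain is fixed in both limits, so only $x$ and $E$ are random. As $Z$ is ergodic under translations, the first limit is unchanged if $x$ is sampled from any fixed subset of positive area.
\end{remark}

We know of no published example of a Euclidean domain with either property. The theorem does not settle the two predictions for chaotic billiards with smooth boundary, nor the lattice problem on Jordan domains in \cite{MV}. Our domain is infinitely connected. Moreover, almost every billiard trajectory of $R$ misses $F$, so the classical motion in $\Omega$ is integrable.

The formulation of Berry's conjecture by local limits is due to Ingremeau \cite{Ing} and to Ab\'ert, Bergeron and Le Masson \cite{ABL}. Bourgain \cite{Bou} found Gaussian waves among specially chosen eigenfunctions in the degenerate eigenspaces of the square torus; see \cite{EGP} for integrable billiards. Most other results concern sequences of random operators. For random regular graphs, see \cite{BS} on eigenvectors and \cite{HHW,OAI} on eigenvalues. See also \cite{VV} for Schr\"odinger operators on long boxes, and \cite{Moy} for smoothed statistics of randomly perturbed chaotic systems.

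The closest earlier model is \v Seba's rectangle with a point scatterer \cite{Seba}. One scatterer does not give random matrix behavior; see \cite{RU,KU}. In the physics literature, Cheon and Shigehara \cite{CS} studied several scatterers and the logarithmic decay of their strength with the energy. That small holes act through their capacity goes back to Rauch and Taylor \cite{RT}.

Here is the idea of the proof. A fixed disc, however small, eventually scatters a positive fraction of all waves, and then the explicit spectrum of the rectangle is of little use. Our set $F$ never reaches this stage. At energy $e^\ell$ it looks like $\ell^\beta$ points, each of capacity about $1/\ell$. Their positions are random on the scale of the wavelength. Together they couple nearby levels of the rectangle with variance $\ell^{\beta-2}$, which tends to infinity, and the central limit theorem makes this coupling Gaussian. Thus the shape itself creates the kind of noise that is added by hand in \cite{MV}. Different energy windows probe $F$ at different frequencies, so their noises are nearly uncorrelated. This gives almost sure convergence.

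We use two deep results: the pair correlation theorem of Eskin, Margulis and Mozes \cite{EMM}, and the universality theorem of Landon, Sosoe and Yau \cite{LSY}. We also borrow Zygmund's observation on additive relations on a circle \cite{Zyg} and Lindeberg's replacement method, as in \cite{Cha}.

\subsection{Open problems}

\begin{problem}
Is there a Jordan domain with the two properties in Theorem \ref{t:main}?
\end{problem}

Our estimates need $\beta$ to be larger than $2$ and close to it. Only the first condition should matter.

\begin{problem}
Does Theorem \ref{t:main} hold for every $\beta>2$, and for the square?
\end{problem}

\begin{problem}
Is there a planar domain for which the whole sequence of eigenfunctions converges to $Z$?
\end{problem}

\section{Statement of a general perturbation result}

We will compare $H_\Omega$ with the following Gaussian model. The unperturbed levels need only be regular on the scale of the noise.

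\begin{theorem}[Diagonal matrices plus weak Gaussian noise]\label{t:gauss}
Let $K\to\infty$ and $K^{20}\le L\le K^C$ for a constant $C$. Let $D=\diag(d_i)$ be real with $\|D\|\le2L$. Assume that
\begin{gather}
\#\{i:|d_i|\le r\}\le 3r\qquad\text{for all }r\ge K,\label{e:count}\\
\sup_{|\Re\zeta|\le AK,\ K/A\le\Im\zeta\le L^{0.7}}\big|\Tr(D-\zeta)^{-1}-\ii\pi\big|\to0\qquad\text{for every fixed }A.\label{e:flat}
\end{gather}
Let $W$ be real symmetric with independent centered Gaussian entries, of variance $K_*\asymp K$ off the diagonal and $5K_*/4$ on it. Let $\mu_\alpha,c_\alpha$ be the eigenvalues and unit eigenvectors of $D+W$.
\begin{enumerate}[(i)]
\item If $U$ is uniform on $[0,1]$, then $\sum_\alpha\delta_{\mu_\alpha-KU}$ converges in law to $\Sine$, and its intensity converges to Lebesgue measure.
\item With probability $1-O(K^{-p})$ for every $p$, we have $c_\alpha(i)^2\le K^{-0.99}$ for all $i$ and all $\mu_\alpha\in[0,K]$.
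\item Let $f_i$ be bounded real numbers. Partition $\R$ into intervals $B$ of length $K^{0.1}$, and put $n_B=\#\{i:d_i\in B\}$ and $\varpi_B=(1+\operatorname{dist}(0,B)/K)^{-2}$. If
\begin{equation}\label{e:blocks}
\sum_B\varpi_B\Big|\sum_{d_i\in B}f_i\Big|=o(K),\qquad \sum_B\varpi_Bn_B^2\le K^{1.2},
\end{equation}
then $\E\sum_{\mu_\alpha\in[0,K]}\big(\sum_if_ic_\alpha(i)^2\big)^2=o(K)$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

\subsection{Notation}

Inner products on $R$ use the probability measure $dx/4\pi$. The Dirichlet eigenfunctions of $R$ are
\[
\varphi_i(x)=2\sin(\xi_i^1x^1)\sin(\xi_i^2x^2),\qquad \xi_i=(\pi m/a,\ an/4),\qquad m,n\ge1,
\]
and we extend them to $\R^2$ by this formula. Put $E_i=|\xi_i|^2$, and let $\theta_i\in(0,\pi/2)$ be the argument of $\xi_i$.

The energy scale $\Lambda$ runs through the powers of $2$. We set $k=\sqrt\Lambda$, $\ell=\log\Lambda$ and
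\[
K=\ell^{\beta-2}=\ell^{0.005},\qquad \kappa=\ell^{0.01},\qquad L=\ell^{100},\qquad \delta=\ell^{-300},\qquad\varepsilon=\delta^5 .
\]
A quantity is \emph{negligible} if it is $O(K^{-p})$ for every $p$. Events of probability $O(\ell^{-1.1})$ almost surely occur for only finitely many $\Lambda$.

Fix an interval $\mathbb I\subset[1,2]$ with rational endpoints, and let $E_0$ be uniform on $\Lambda\mathbb I$. A statement holds for \emph{most} $E_0$ if it holds uniformly on a set of probability $1-o(1)$. The \emph{window} of $E_0$ is $I=\{i:|E_i-E_0|\le L\}$. Let $P$ be the orthogonal projection onto the span of $(\varphi_i)_{i\in I}$, and let $\phi(y)=(\varphi_i(y))_{i\in I}$.

\subsection{Weighted norms}

For a real diagonal matrix $D$ and a number $\kappa\ge1$, write $w=(|D|+\kappa)^{-1}$ and $\hat X=w^{1/2}Xw^{1/2}$.

\begin{lemma}\label{l:weights}
Let $|\Re z|\le\kappa$, with $\Im z$ in a fixed compact subset of $(0,\infty)$. There is $c>0$ with the following property. Let $X$ be real symmetric with $\|\hat X\|\le1/4$, and let $X'$ be any complex matrix with $\|\hat X'\|\le c/\kappa$. Then $G_t=(D+X+tX'-z)^{-1}$ satisfies $\|w^{-1/2}G_tw^{-1/2}\|\lesssim\kappa$ for $t\in[0,1]$. If $b,b'$ are vectors with entries in $[-2,2]$, then
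\[
|\partial_t^p\Tr G_t|+|\partial_t^p\,b^TG_tb'|\lesssim_p\kappa^{p+1}\|\hat X'\|^p\Tr w .
\]
\end{lemma}
\begin{proof}
Let $z_*=\Re z+\ii\kappa$ and $G_*=(D+X-z_*)^{-1}$. Since $|D-z_*|\ge w^{-1}/3$, a Neumann series gives $\|w^{-1/2}G_*w^{-1/2}\|\le12$. Now use $\|w\|\le1/\kappa$ in the identity
\[
G_0=G_*+(z-z_*)G_*^2+(z-z_*)^2G_*G_0G_* .
\]
This proves the first bound for $t=0$, and a second Neumann series extends it to $t\le 1$. For the derivatives, insert $w^{\pm1/2}$ between the factors of $G_t(X'G_t)^p$.
\end{proof}

We check the hypothesis on $\hat X$ with the matrix Bernstein inequality \cite{Tropp}. If $S$ is a sum of independent centered symmetric $n\times n$ matrices of norm at most $\rho$, then
\begin{equation}\label{e:tropp}
\mathbb P(\|S\|\ge t)\le2n\exp\Big(-\frac{t^2/2}{\|\E S^2\|+\rho t/3}\Big).
\end{equation}
For a centered Gaussian symmetric matrix $S$, the same bound holds with $\rho=0$.

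\subsection{Poisson transforms}

The Poisson transform of a measure $\mathfrak m$ on $\R$ is $z\mapsto\int\Im(x-z)^{-1}\mathfrak m(dx)$, for $\Im z>0$.

\begin{lemma}\label{l:poisson}
Consider two sequences of random measures with values in the positive semidefinite matrices of a fixed size. Assume that the Poisson transform of one sequence is tight at $\ii$, and that the finite dimensional distributions of the two transforms have the same subsequential limits. Then the measures have the same subsequential limits in law, for the vague topology.
\end{lemma}
\begin{proof}
By Harnack's inequality, both transforms are tight for locally uniform convergence. The Herglotz measure on $\R$ of a positive harmonic function depends continuously on the function. Polarization handles the off-diagonal entries.
\end{proof}

\subsection{The results of Eskin--Margulis--Mozes and Landon--Sosoe--Yau}

\begin{theorem}[{\cite[Theorem 1.3]{EMM}}]\label{t:emm}
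Let $\varrho>0$ be Diophantine and $\mathcal Q(x)=x_1^2+\varrho x_2^2-x_3^2-\varrho x_4^2$. Let $\mathcal S=\{x\in\R^4:|x|<r(x/|x|)\}$ with $r$ positive and continuous, and let $0\notin(s,t)$. As $T\to\infty$, the number of integer points in $\{x\in T\mathcal S:s<\mathcal Q(x)<t\}$ is asymptotic to the volume of this set.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.2]{LSY}}]\label{t:lsy}
Fix $c,C>0$. Let $V$ be an $n\times n$ real diagonal matrix with $\|V\|\le n^C$, and let $m_V(z)=\frac1n\Tr(V-z)^{-1}$. Let $n^{c-1}\le g\le n^{-c}$, $G\le n^{-c}$ and $gn^c\le t\le n^{-c}G^2$. Assume that $c\le\Im m_V(x+\ii\eta)\le C$ for $|x|\le G$ and $g\le\eta\le10$. Add to $V$ a GOE matrix with off-diagonal variance $t/n$. Then at any energy $|x|\le G/2$, the correlation functions, scaled by $n\rho_t(x)$, converge vaguely to those of $\Sine$. Here $\rho_t$ is the density of the free convolution of the empirical measure of $V$ with the semicircle law of variance $t$.
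\end{theorem}

\section{The spectrum of the rectangle}

\subsection{Pair correlation}

We have $E_i=\pi^2a^{-2}(m^2+\varrho n^2)$, where $\varrho=a^4/16\pi^2$ is Diophantine for almost every $a$. In particular, the levels are distinct. The points $\xi_i$ have density $\frac2\pi\,dE\,d\theta$, and the regions in Theorem \ref{t:emm} determine vague convergence. So for continuous $f$ on $[0,\pi/2]$ with mean $\bar f$, and for $\chi\in C_c(\R)$,
\[
\sum_{i\ne j,\ E_i\le T}f(\theta_i)f(\theta_j)\chi(E_i-E_j)=T\bar f^{\,2}\int\chi+o(T).
\]
Let $\nu_f=\sum_if(\theta_i)\delta_{E_i}-\bar f\,dx$. For $b\ge1$ define $h_{f,b}(x)=\nu_f((x-b,x])/b$ on $[0,4\Lambda]$, and extend it by zero. Expanding the square and using Weyl's law, we get
\begin{equation}\label{e:pair}
\limsup_{\Lambda\to\infty}\Lambda^{-1}\|h_{f,b}\|_2^2\lesssim_f\frac1b,\qquad\qquad\sum_{E_i,E_j\le T}e^{-|E_i-E_j|}\lesssim T .
\end{equation}

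\subsection{Close pairs and fourth moments}

Say that $i\ne j$ are \emph{$h$-close} if $|\xi_i^1-\xi_j^1|\le h$ or $|\xi_i^2-\xi_j^2|\le h$. The next lemma is proved in the appendix. From now on, $a$ is fixed so that this lemma and \eqref{e:pair} hold.

\begin{lemma}\label{l:close}
For almost every $a$, all $T\ge2$ and all $h\ge1$,
\[
\sum_{\substack{i,j\ h\text{-close}\\E_i,E_j\le T}}\frac1{1+|E_i-E_j|}\lesssim h\sqrt T\log^6T .
\]
\end{lemma}

Call $E_0$ \emph{separated} if its window has no $\delta k$-close pair, and both coordinates of $\xi_i$ are at least $\delta k$ for all $i\in I$. A given level lies in the window with probability $O(L/\Lambda)$. So by Lemma \ref{l:close}, separation fails with probability $O(L^2\delta\ell^6)=o(1)$.

Let $\Xi(E_0)=\{(\pm\xi_i^1,\pm\xi_i^2):i\in I\}$. If $E_0$ is separated, the points of this set are at least $\delta k$ apart. Two separated energies $E_0,E_0'$ \emph{resonate} if there are $\zeta_1,\zeta_2\in\Xi(E_0)$ and $\zeta_3,\zeta_4\in\Xi(E_0')$ with $\zeta_1+\zeta_2\ne0$ and $|\zeta_1+\zeta_2+\zeta_3+\zeta_4|<\delta^4k$.

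Call a random point \emph{spread} if it equals $y_0+rY$, where $y_0$ and $r\ge1/(\varepsilon k)$ are deterministic and $Y$ has the law of $Y_u$. This law has a smooth density, so for a spread point $y$,
\begin{equation}\label{e:spread}
\E e^{\ii\zeta\cdot y}\ \text{ is negligible whenever }|\zeta|\ge\delta^4k .
\end{equation}

\begin{lemma}\label{l:four}
Let $E_0$ be separated with $|I|\lesssim L$.
\begin{enumerate}[(i)]
\item If $y$ is spread and $\phi=\phi(y)$, then up to negligible errors
\[
\E\phi_i\phi_j=\delta_{ij},\qquad\Cov(\phi_i\phi_j,\phi_{i'}\phi_{j'})=\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'}-\tfrac34\one(i=j=i'=j').
\]
\item An independent copy $E_0'$ resonates with $E_0$ with probability $O(L^3\delta^3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that $\zeta_1,\dots,\zeta_4\in\Xi(E_0)$ have sum $O(\delta^4k)$. View $z_p=\zeta_p/|\zeta_p|$ as unit complex numbers. Their sum is $O(\delta^4)$, so
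\[
|(z_1+z_2)(z_1+z_3)(z_2+z_3)|=\big||z_1+z_2+z_3|^2-1\big|=O(\delta^4).
\]
Hence two of the $\zeta_p$ have sum $O(\delta^{4/3}k)$. By separation they are opposite, and then so are the other two. Now expand each $\varphi_i$ into four plane waves. By \eqref{e:spread}, only terms that split into opposite pairs contribute. This gives $\E\phi_i\phi_j=\delta_{ij}$, $\E\phi_i^2\phi_j^2=1$ for $i\ne j$, and $\E\phi_i^4=(3/2)^2$. The other fourth moments are negligible.

(ii) There are $O(L^2)$ choices of $\zeta=-\zeta_1-\zeta_2$, and each has $|\zeta|\ge\delta k$. Suppose that $\zeta_3+\zeta_4=\zeta+O(\delta^4k)$. Since $|\zeta_3|^2-|\zeta_4|^2=O(L)$, we get $(2\zeta_3-\zeta)\cdot\zeta=O(\delta^4k^2)$. So $\zeta_3$ lies in a strip of width $O(\delta^3k)$, which leaves $O(\delta^3\Lambda)$ choices. Each belongs to $\Xi(E_0')$ with probability $O(L/\Lambda)$.
\end{proof}

\subsection{Distant levels}

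Let $\Lambda'=\ell^{30}\Lambda$, and define
\[
\gamma_i(z)=\frac{\one(i\notin I)}{E_i-E_0-z}-\frac1{E_i+\Lambda},\qquad\gamma_i=\gamma_i(0),\qquad S=\sum_{E_i\le\Lambda'}\frac1{L+|E_i-E_0|},
\]
\[
Q(y,y')=\sum_{E_i\le\Lambda'}\gamma_i\varphi_i(y)\varphi_i(y'),\qquad Q_0=\sum_{E_i\le\Lambda'}\gamma_i .
\]

\begin{lemma}\label{l:far}
Averaging over $E_0$, we have $\E S\lesssim\ell$, $\E Q_0^2\lesssim1$, and $\E Q(y,y')^2\lesssim1$ uniformly in $y,y'$. If $y$ is spread and independent of $E_0$, and $y'$ is fixed, then
\[
\E Q(y,y')^2+\E\big(Q(y,y)-Q_0\big)^2\lesssim\ell^{-60}.
\]
\end{lemma}
\begin{proof}
The bound on $S$ follows from Weyl's law. Consider next $\sum_{E_i\le\Lambda'} f_i\gamma_i$ with $|f_i|\le4$. The levels above $4\Lambda$ contribute $O(1)$, because there $|\gamma_i|\lesssim\Lambda/E_i^2$. So do the terms $1/(E_i+\Lambda)$ of the other levels. What remains is, up to sign, the convolution of $\sum_{E_i\le4\Lambda}f_i\delta_{E_i}$ with $\one(|x|>L)/x$, evaluated at $E_0$. The Fourier transform of this kernel is $O(1/(1+|t|))$. By Plancherel's theorem, the squared $L^2$ norm of the convolution is $O(\sum_{E_i,E_j\le4\Lambda} e^{-|E_i-E_j|})$. This is $O(\Lambda)$ by \eqref{e:pair}.

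For the last claim, write $\varphi_i(y)^2-1$ as the sum of three terms: $-\cos(2\xi_i^1y^1)$, $-\cos(2\xi_i^2y^2)$ and their product. Expand the squares of the resulting three sums and of $Q(y,y')$, and average over $y$. By \eqref{e:spread}, the coefficient of $\gamma_i\gamma_j$ is negligible unless $i=j$ or $i,j$ are $\delta k$-close. Since $|\gamma_i|\lesssim1/(L+|E_i-E_0|)$,
\[
\E|\gamma_i\gamma_j|\lesssim\frac{\ell}{\Lambda(L+|E_i-E_j|)} .
\]
The diagonal terms sum to $O(\ell\Lambda'/(\Lambda L))=O(\ell^{-69})$. The close pairs give $O(\delta\ell^{22})$ by Lemma \ref{l:close}. The remaining sum is negligible by \eqref{e:pair}.
\end{proof}

\subsection{Regularity}

\begin{lemma}\label{l:reg}
Let $0\le\sigma_0\le\ell^2$ be independent of $E_0$, and let $\sigma=\sigma(E_0)$ satisfy $|\sigma-\sigma_0|\lesssim K|Q_0|$. For most $E_0$, the matrix $D=\diag(E_i+\sigma-E_0)_{i\in I}$ satisfies \eqref{e:count} and \eqref{e:flat}. Moreover, for most $E_0$, condition \eqref{e:blocks} holds with $f_i=f(\theta_i)-\bar f$ for each $f$ in a given countable family of continuous functions.
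\end{lemma}
\begin{proof}
By Lemma \ref{l:far} and a diagonal argument, we may fix $A$ and $f$ and assume $|\sigma-\sigma_0|\le AK$. Put $E_*=E_0-\sigma_0$. Let $\mathsf M$ be the Hardy--Littlewood maximal operator and $\mathsf H$ the maximal truncated Hilbert transform. Both are bounded on $L^2$. By \eqref{e:pair}, the variable $m_b=(\mathsf Mh_{1,b}+\mathsf Hh_{1,b})(E_*)$ satisfies $\limsup\E m_b^2\lesssim1/b$.

The number of levels in $[x_1,x_2]$ is at most $\int_{x_1}^{x_2+b}(1+h_{1,b})$. So the count in \eqref{e:count} is at most $2r+b+O_A(rm_b)$.

For \eqref{e:flat}, put $\zeta'=\zeta+E_0-\sigma$. Then $|\Re\zeta'-E_*|\lesssim_A\Im\zeta'$, and
\[
\Tr(D-\zeta)^{-1}=\int_{|x-E_0|\le L}\frac{dx}{x-\zeta'}+\int_{|x-E_0|\le L}\frac{\nu_1(dx)}{x-\zeta'} .
\]
The first integral is $\ii\pi+o(1)$. In the second, replace $\nu_1(dx)$ by $h_{1,b}(x)dx$. This costs $O_A(b(1+m_1)/K)$, plus endpoint terms that tend to zero in probability. The new integral differs by $O_A(\mathsf Mh_{1,b}(E_*))$ from the Hilbert transform at $E_*$ truncated to $\Im\zeta\le|x-E_*|\le L$. Hence it is $O_A(m_b)$. Letting $\Lambda\to\infty$ and then $b\to\infty$ proves \eqref{e:count} and \eqref{e:flat}.

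Finally, partition $[0,4\Lambda]$ into intervals $B$ of length $K^{0.1}$, and translate them by $\sigma-E_0$ to get the intervals in \eqref{e:blocks}. By \eqref{e:pair}, $\sum_Bn_B^2\lesssim K^{0.1}\Lambda$. Comparing $\nu_{f-\bar f}(B)$ with $\int_Bh_{f-\bar f,b}$, and using \eqref{e:pair} and Cauchy--Schwarz for the endpoint terms, we get $\sum_B|\nu_{f-\bar f}(B)|=o(\Lambda)$. Each weight $\varpi_B$ is $O_A((1+\operatorname{dist}(E_*,B)/K)^{-2})$, which has mean $O_A(K/\Lambda)$. The two intervals cut by the ends of the window have weight $O(K^2/L^2)$ and can be ignored. Markov's inequality gives \eqref{e:blocks}.
\end{proof}

\section{From the domain to a finite matrix}

\subsection{The Cantor set at a given energy}

If $v$ is a child of $u$, then $r_v\le\min(r_u^{\sqrt q},r_u/1000)$. So the discs $\D(y_v,4r_v)$ of the two children lie in $\D(y_u,2r_u)$, at distance at least $r_u/2$ from each other. Write $F_u=F\cap\overline\D(y_u,2r_u)$.

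A \emph{pin} is the first word along an infinite ray of the binary tree with $r_u\le\varepsilon/k$. A \emph{group} is the first word along a ray with $r_g<1/(\varepsilon k)$. For large $\Lambda$, a group is either itself a pin, called a \emph{single}, or the parent of two pins, called \emph{twins}. Twins are at distance at least $\varepsilon/(2k)$, and pins in different groups are at distance at least $1/(2\varepsilon k)$.

Let $\mathcal F$ be generated by all the variables in the construction except the vectors $Y_g$ of the groups. Given $\mathcal F$, the groups are translated independently, and each pin has a spread position $y_u$.

Let $\cE(f,f')=\frac1{4\pi}\int(\nabla f\cdot\nabla f'+\Lambda ff')\,dx$. In the whole plane, this form has Green kernel $2\mathsf K_0(k|x-y|)$, where $\mathsf K_0$ is the Macdonald function. Let $s_u$ be the corresponding capacity of $F_u$. It is translation invariant, so it is $\mathcal F$-measurable. We refer to \cite{FOT} for the basic potential theory used below. See the appendix for the proof of the next lemma.

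\begin{lemma}\label{l:pins}
The number of pins is $M\asymp\ell^\beta$, and every pin has $s_u\asymp1/\ell$. Outside an $\mathcal F$-measurable event of negligible probability, there are at most $\ell^{1.02}$ twins.
\end{lemma}

We work outside this event, which almost surely occurs for only finitely many $\Lambda$. For $|Q_0|\le\log\ell$, set
\[
\tilde s_u=\frac{s_u}{1+Q_0s_u},\qquad\sigma_0=\sum_us_u,\qquad\sigma=\sum_u\tilde s_u,\qquad K_*=\sum_{u\text{ single}}\tilde s_u^2\asymp K,
\]
\[
D=\diag(E_i+\sigma-E_0)_{i\in I},\qquad X_g=\sum_{u\text{ pin of }g}\tilde s_u\big(\phi(y_u)\phi(y_u)^T-1\big),\qquad X=\sum_gX_g .
\]
Note that $|\sigma-\sigma_0|\lesssim K|Q_0|$. Call $E_0$ \emph{regular} if it is separated, $|Q_0|\le\log\ell$, $S\le\ell^2$, and the conclusions of Lemma \ref{l:reg} hold for the functions
\[
f_t(\theta)=\cos(t^1\cos\theta)\cos(t^2\sin\theta),\qquad t\in\mathbb Q^2 .
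\]
Most $E_0$ are regular, and the set of regular energies is $\mathcal F$-measurable. For a regular energy, \eqref{e:count} gives $|I|\lesssim L$ and $\Tr w\lesssim\log\ell$.

\subsection{The resolvent in the window}

\begin{proposition}\label{p:reduce}
Almost surely, the following holds for most $E_0$. For all $|z|\le\kappa$ with $\Im z>0$,
\[
P(H_\Omega-E_0-z)^{-1}P=(D+X+\mathcal R(z)-z)^{-1},\qquad\max_{i,j}|\mathcal R_{ij}(z)|\le\ell^{-1/3}.
\]
\end{proposition}
\begin{proof}
\emph{An exact formula.} Give $H^1_0(R)$ the inner product $\cE$, extended bilinearly to complex functions. Let $\Pi$ be the orthogonal projection onto the complement $\mathcal N$ of $H^1_0(\Omega)$. Two functions that agree quasi-everywhere on $F$ have the same projection. Put $\tilde\varphi_i=\Pi\varphi_i$, and define an operator on $\mathcal N$ by
\[
\Gamma n=\sum_i\gamma_i(z)\,\cE(n,\tilde\varphi_i)\,\tilde\varphi_i .
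\]
Let $p=Pp$ and $f=(H_\Omega-E_0-z)^{-1}p$. The functional $f'\mapsto\cE(f,f')-(E_0+z+\Lambda)\langle f,f'\rangle-\langle p,f'\rangle$ vanishes on $H_0^1(\Omega)$. So it equals $-\cE(n,f')$ for some $n\in\mathcal N$. In terms of coefficients in the basis $(\varphi_i)$,
\[
(E_i-E_0-z)f_i=p_i-\cE(n,\tilde\varphi_i),\qquad(E_i+\Lambda)n_i=\cE(n,\tilde\varphi_i).
\]
As $\Pi f=0$, we have $n=\sum_i(n_i+f_i)\tilde\varphi_i$. Substituting the formulas for all $n_i$, and for $f_i$ with $i\notin I$, gives $(1+\Gamma)n=\sum_{i\in I}f_i\tilde\varphi_i$. Hence, if $1+\Gamma$ is invertible,
\begin{equation}\label{e:exact}
P(H_\Omega-E_0-z)^{-1}P=\big(\diag(E_i-E_0)+\mathcal W-z\big)^{-1},\qquad\mathcal W_{ij}=\cE\big(\tilde\varphi_i,(1+\Gamma)^{-1}\tilde\varphi_j\big).
\end{equation}

\emph{Reduction to the pins.} For each pin, take a cutoff $\chi_u$ equal to $1$ on $\D(y_u,3r_u)$ and supported in $\D(y_u,4r_u)$, with $|\nabla\chi_u|\lesssim1/r_u$. The supports are disjoint, so for smooth functions $f_u$,
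\begin{equation}\label{e:cutoff}
\Big\|\Pi\sum_u\chi_uf_u\Big\|_\cE^2\lesssim\sum_u\sup_{\D(y_u,4r_u)}\big(|f_u|+r_u|\nabla f_u|\big)^2 .
\end{equation}
Put $e_u=\Pi\chi_u$. For $E_i\le\Lambda'$, this gives $\|\tilde\varphi_i\|^2_\cE\lesssim M$ and
\[
\Big\|\tilde\varphi_i-\sum_u\varphi_i(y_u)e_u\Big\|_\cE\lesssim\sqrt{M\Lambda'}\,\varepsilon/k\le\ell^{-1000}.
\]
The functions $\varphi_i/\sqrt{E_i+\Lambda}$ are $\cE$-orthonormal. So the terms of $\Gamma$ with $E_i>\Lambda'$ form an operator of norm $O(\Lambda/\Lambda')$. In the other terms, replacing $\gamma_i(z)$ by $\gamma_i$ costs $O(MS\kappa/L)$. Therefore, with $\mathsf Q_{uv}=Q(y_u,y_v)$,
\begin{equation}\label{e:gamma}
\Gamma=\sum_{u,v}\mathsf Q_{uv}\,\cE(\cdot,e_v)\,e_u+O(\ell^{-30})\qquad\text{in operator norm.}
\end{equation}

\emph{The Gram matrix $\mathsf T_{uv}=\cE(e_u,e_v)$.} Let $\mathfrak e_u$ be the whole-plane equilibrium measure of $F_u$. It has mass $s_u$, and its potential $g_u$ equals $1$ quasi-everywhere on $F_u$. Let $h_u$ be its Green potential in $R$. Then $h_u\in\mathcal N$ and $\cE(h_u,f)=\int f\,d\mathfrak e_u$. By the maximum principle, $g_u-h_u$ is $O(e^{-ck})$ in $C^1$ near $F$.

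We have $\cE(h_u,e_v)=s_u\delta_{uv}$, so
\[
\mathsf T_{uv}=2s_u\delta_{uv}-\int h_u\,d\mathfrak e_v+\cE(e_u-h_u,e_v-h_v).
\]
Let $v\ne u$. On $\D(y_v,4r_v)$, the quantity $|h_u|+r_v|\nabla h_u|$ is $O(\ell^{-1}\log\ell)$ if $u,v$ are twins of one group. Otherwise it is negligible, since $\mathsf K_0$ decays exponentially. Also,
\[
e_u-h_u=\Pi\Big(\chi_u(g_u-h_u)-\sum_{v\ne u}\chi_vh_u\Big).
\]
Apply \eqref{e:cutoff} to linear combinations of these functions. We conclude that, up to a negligible error, $\mathsf T-\diag(s_u)$ is supported on the block indexed by the twins, and has norm $O(\ell^{-2}\log^2\ell)$.

\emph{The matrix $\mathsf Q$.} Consider the sum of $\mathsf Q_{uv}^2$ over pins in different groups, plus the sum of $(\mathsf Q_{uu}-Q_0)^2$ over singles. By Lemma \ref{l:far}, its expectation over $F$ and $E_0$ is $O(M^2\ell^{-60})$. By Markov's inequality and Borel--Cantelli, almost surely it is at most $\ell^{-40}$ for most $E_0$. The sum of $\mathsf Q_{uv}^2$ within groups of twins has mean $O(\ell^{1.02})$ over $E_0$, whatever the positions. So it is at most $\ell^{1.1}$ for most $E_0$. Thus, up to an error of norm $O(\ell^{-20})$, the matrix $\mathsf Q$ is block diagonal. It equals the scalar $Q_0$ on the singles and has norm at most $\ell^{0.55}$ on the twins.

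\emph{Conclusion.} By \eqref{e:gamma}, $\|\Gamma\|\lesssim\|\mathsf T\|\|\mathsf Q\|+\ell^{-30}=o(1)$, so \eqref{e:exact} applies. Summing the Neumann series gives
\[
\mathcal W_{ij}=\sum_{u,v}\varphi_i(y_u)\big(\mathsf T(1+\mathsf Q\mathsf T)^{-1}\big)_{uv}\varphi_j(y_v)+O(M\ell^{-30}).
\]
The middle matrix is $\diag(\tilde s_u)$, plus a matrix of norm $O(\ell^{-1.45})$ supported on the twins, plus $O(\ell^{-20})$. Since $|\varphi_i|\le2$, we get $\mathcal W_{ij}=\sum_u\tilde s_u\varphi_i(y_u)\varphi_j(y_u)+O(\ell^{1.02-1.45})$.
\end{proof}

\section{Replacing the pins by Gaussian noise}

Fix $t_1,\dots,t_n\in\mathbb Q^2$ and finitely many points $z_l$ in the upper half plane. Let $x,x'$ be uniform in $R$ and $U$ uniform in $[0,1]$, all independent. List the points $x+t_m/\sqrt{E_0}$ and $x'+t_m/\sqrt{E_0}$ as $x_1,\dots,x_{2n}$. For a function $G(z)$ with values in the $I\times I$ matrices, consider the observables
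\begin{equation}\label{e:obs}
\Im\Tr G(KU+z_l),\qquad\Im\phi(x_m)^TG(KU+z_l)\phi(x_{m'}).
\end{equation}
Apply to them a fixed bounded smooth function with bounded derivatives, and average over $x,x',U$. Denote the result by $\Psi(X)$ if $G=(D+X-z)^{-1}$, and by $\Psi_\Omega$ if $G=P(H_\Omega-E_0-z)^{-1}P$. Let $W$ be the Gaussian matrix of Theorem \ref{t:gauss}, with the variance $K_*$ defined above.

\begin{proposition}\label{p:compare}
Almost surely, $\E_{E_0}\big[\one(E_0\text{ regular})\,(\Psi_\Omega-\E_W\Psi(W))\big]\to0$.
\end{proposition}
\begin{proof}
Condition on $\mathcal F$ and fix a regular $E_0$. For a single $u$, let $W_u$ be an independent copy of $\tilde s_uW/\sqrt{K_*}$. For a group of twins, let $W_g=0$. Then $\sum_gW_g$ has the law of $W$.

\emph{A priori bounds.} We have $\|\hat X_g\|\lesssim\ell^{-1}\Tr w$. By Lemma \ref{l:four}, $\E X_g$ is negligible. Since $\phi^Tw\phi\le4\Tr w$, we also have $\|\E\hat X_g^2\|\lesssim\ell^{-2}\Tr w/\kappa$. The same second moment bound holds for $\hat W_g$. Summed over $g$, these bounds give $O(K\Tr w/\kappa)=O(\log\ell/K)$. So by \eqref{e:tropp}, any given sum $X^\circ$ of some $X_g$ and some $W_g$ satisfies $\|\hat X^\circ\|\le1/4$ outside an event of negligible probability. Likewise, $\|\hat W_g\|\le\kappa/\ell$ outside such an event.

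When these bounds hold, Lemma \ref{l:weights} and the chain rule give
\begin{equation}\label{e:der}
|\partial_t^p\Psi(X^\circ+tX')|\lesssim(\kappa^4/\ell)^p\qquad\text{for }X'\in\{X_g,W_g\},\ t\in[0,1],\ p\le3 .
\end{equation}
Moreover, the first two partial derivatives of $\Psi$ in the matrix entries are bounded at $X^\circ$ by powers of $\kappa$.

\emph{The mean.} Replace the $X_g$ by the $W_g$ one at a time, and expand $\Psi$ around the sum of the other terms. For a single, the first two moments of $X_g$ and $W_g$ agree up to negligible errors, by Lemma \ref{l:four}. For twins, the first moments agree in the same sense. So \eqref{e:der} gives
\begin{equation}\label{e:lind}
\big|\E[\Psi(X)\mid\mathcal F]-\E_W\Psi(W)\big|\lesssim M(\kappa^4/\ell)^3+\ell^{1.02}(\kappa^4/\ell)^2\to0 .
\end{equation}

\emph{The variance.} Let $\bar\Psi=\E_{E_0}[\one(E_0\text{ regular})\Psi(X)]$, and define $\bar\Psi_g$ in the same way with $X-X_g$ in place of $X$. The Efron--Stein inequality gives $\Var(\bar\Psi\mid\mathcal F)\le\sum_g\E[(\bar\Psi-\bar\Psi_g)^2\mid\mathcal F]$.

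Let $\mathcal L_{E_0}$ be the derivative of $\Psi$ at $X-X_g$ in the direction $X_g$. Set it to zero if $E_0$ is not regular or $\|\hat X-\hat X_g\|>1/4$. By \eqref{e:der},
\[
\bar\Psi-\bar\Psi_g=\E_{E_0}\mathcal L_{E_0}+O(\kappa^8/\ell^2),
\]
up to an error with negligible second moment. Given all the other groups, $\mathcal L_{E_0}$ is a trigonometric polynomial in the spread point $y_g$. Its frequencies are nonzero sums of two points of $\Xi(E_0)$, and its coefficients are bounded by powers of $\ell$. By \eqref{e:spread}, the mean of $\mathcal L_{E_0}\mathcal L_{E_0'}$ is negligible unless $E_0$ and $E_0'$ resonate. Since $|\mathcal L_{E_0}|\lesssim1$, Lemma \ref{l:four} shows that $\E_{E_0}\mathcal L_{E_0}$ has second moment $O(L^3\delta^3)$. Hence
\[
\Var(\bar\Psi\mid\mathcal F)\lesssim M\kappa^{16}\ell^{-4}\le\ell^{-1.8}.
\]
This is summable over dyadic $\Lambda$, so $\bar\Psi-\E[\bar\Psi\mid\mathcal F]\to0$ almost surely.

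\emph{The remainder.} By the a priori bound and Borel--Cantelli, almost surely $\|\hat X\|\le1/4$ for most $E_0$. In Proposition \ref{p:reduce}, we have $\|\hat{\mathcal R}\|\le\|\hat{\mathcal R}\|_\HS\le\ell^{-1/3}\Tr w$. So Lemma \ref{l:weights} gives $\Psi_\Omega-\Psi(X)=O(\kappa^3\ell^{-1/3})$ for most $E_0$. Together with \eqref{e:lind} and the variance bound, this proves the claim.
\end{proof}

\section{The Gaussian model -- the proof of Theorem \ref{t:gauss}}

\subsection{A weak local law}

Let $\eta_*=K^{1/200}$. The next lemma follows the standard Schur complement method; see \cite{BK}.

\begin{lemma}\label{l:local}
Let $W_1$ be real symmetric with independent centered Gaussian entries, of variance $K_1\asymp K$ off the diagonal and $O(K)$ on it. Outside an event of negligible probability, $G=(D+W_1-z)^{-1}$ satisfies
\[
\Tr G=\ii\pi+o(1),\qquad\Im G_{ii}\lesssim\frac{K+\Im z}{(K+|d_i|)^2},
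\]
uniformly for $|\Re z|\le2K$ and $\eta_*\le\Im z\le L^{0.6}$. Moreover, for $E\in[0,K]$ and $r\ge\eta_*$, the matrix $D+W_1$ has $O(r)$ eigenvalues in $[E-r,E+r]$.
\end{lemma}
\begin{proof}
Write $\eta=\Im z$, $m=\Tr G$ and $m_D(z)=\Tr(D-z)^{-1}$. Let $G^{(i)}$ be the resolvent of the minor without index $i$, and let $b_i$ be the $i$th column of $W_1$ without its diagonal entry. The dimension is at most $6L$. By the Hanson--Wright inequality and a net in $z$, we may assume that $\|W_1\|\le L^{0.55}$, that $|(W_1)_{ii}|\le K^{0.6}$, and that
\[
|b_i^TG^{(i)}b_i-K_1\Tr G^{(i)}|\le K\eta_*^{1/4}\big(\Im\Tr G^{(i)}/\eta\big)^{1/2}+1
\]
for all $i$ and $z$. By interlacing, $|m-\Tr G^{(i)}|\le\pi/\eta$.

Suppose that $|m-\ii\pi|\le1$ at $z$, and put $\zeta=z+K_1m$. Then $\Im\zeta\ge\eta+2K_1$ and $|\Re\zeta|\lesssim K$. Schur's formula gives
\[
1/G_{ii}=d_i-\zeta+O(K\eta_*^{-1/4}).
\]
This implies the bound on $\Im G_{ii}$. Summing $G_{ii}$ over $i$ and using \eqref{e:flat}, we get
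\[
m=m_D(\zeta)+O\big(\eta_*^{-1/4}K\,\Im m_D(\zeta)/\Im\zeta\big)=\ii\pi+o(1).
\]
At $\eta=L^{0.6}$, the resolvent identity gives $|m-m_D(z)|\lesssim\|W_1\|\Im m_D(z)/\eta=o(1)$. So the supposition holds there, and by continuity it holds down to $\eta_*$.

For $r\le L^{0.6}$, the counting bound follows from $\Im m(E+\ii r)\lesssim1$. For larger $r$, use \eqref{e:count} and $\|W_1\|\le L^{0.55}$.
\end{proof}

In particular, an interval in $[-K,3K/2]$ of length $r\gg\eta_*$ contains $(1+o(1))r$ eigenvalues. For $W_1=W$, this proves the claim on the intensity in part (i), and shows that $\Im\Tr G(KU+\ii)$ has bounded mean.

\subsection{Eigenvalues}

Theorem \ref{t:lsy} needs regularity on a longer interval than we have, so we first cut the matrix down. Let $K'=K^{0.01}$ and $N=K^{1/2}$. Write $W=W_1+W_2$, where $W_2$ is an independent GOE matrix with off-diagonal variance $K'$. Condition on $U$, and on a matrix $W_1$ satisfying Lemma \ref{l:local}. By orthogonal invariance of $W_2$, we may take $V=D+W_1-KU$ to be diagonal.

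Split the indices into inner ones, with $|V_{ii}|\le N$, and outer ones. We use the subscripts $\mathrm{in}$ and $\mathrm{out}$ for the two diagonal blocks. There are $n=(2+o(1))N$ inner indices. Use the weight $w=(|V|+K'^2)^{-1}$, for which $\Tr w\lesssim\log K$. By \eqref{e:tropp}, with probability $1-o(1)$,
\[
\|\hat W_2\|\le1/4,\qquad\|\hat W_{2,\mathrm{out}}\|\le K'N^{-1/2}.
\]

Fix $z$ in the upper half plane, and let $G=(V+W_2-z)^{-1}$. By Lemma \ref{l:weights}, $\|w^{-1/2}Gw^{-1/2}\|\lesssim K'^2$. The outer rows of $G$ therefore have squared Hilbert--Schmidt norm $O(K'^4\log K/N)$. Since $\Im G_{ii}=\Im z\sum_j|G_{ij}|^2$, we get $\Im\Tr G_{\mathrm{out}}=o(1)$.

Let $b$ be the block of $W_2$ with inner rows and outer columns, and let $G'=(V_{\mathrm{out}}+W_{2,\mathrm{out}}-z)^{-1}$. Then
\[
G_{\mathrm{in}}=(V_{\mathrm{in}}+W_{2,\mathrm{in}}-z-bG'b^T)^{-1}.
\]
A Neumann series gives $\|G'\|_\HS^2\lesssim\log K/N$ and $\Tr G'=\Tr V_{\mathrm{out}}^{-1}+O(K'N^{-1/2}\log K)$. Put $\sigma'=K'\Tr V_{\mathrm{out}}^{-1}$, a real number of size $O(K'\log K)$. Given $G'$, the matrix $bG'b^T$ has mean $K'\Tr G'$ times the identity, and its entries have variance $O(K'^2\|G'\|_\HS^2)$. By Markov's inequality, the weighted norm of $bG'b^T-\sigma'$ is at most $K'^3N^{-1/2}$ with probability $1-o(1)$. Apply Lemma \ref{l:weights} to the inner block, at the point $z+\sigma'$. As $K'^7N^{-1/2}\log K\to0$, we obtain
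\begin{equation}\label{e:inner}
\Im\Tr G-\Im\Tr(V_{\mathrm{in}}+W_{2,\mathrm{in}}-\sigma'-z)^{-1}\to0\qquad\text{in probability.}
\end{equation}

Now apply Theorem \ref{t:lsy} to $V_{\mathrm{in}}/n$, with $g=\eta_*/n$, $t=K'/n$, window size $n^{-0.1}$ and energy $\sigma'/n$. Write $m_V(z)=\Tr(V_{\mathrm{in}}-nz)^{-1}$. For $|x|\le n^{-0.1}$ and $g\le\eta\le n^{-0.1}$, Lemma \ref{l:local} gives $\Im m_V(x+\ii\eta)=\pi+o(1)$, because the outer eigenvalues contribute $O(\eta)$. For $n^{-0.1}\le\eta\le10$, the eigenvalue counts show that it lies between two positive constants. So the hypotheses hold.

It remains to find the density. By Biane's description of the free convolution \cite{Biane}, $\rho_t(x)=v/(\pi t)$. Here $v$ solves $\Im m_V(y+\ii v)/v=1/t$, for a point $y$ with $|y-x|\le\sqrt t$. The left side of this equation decreases in $v$, so $v=(\pi+o(1))t$ at $x=\sigma'/n$. Hence $\rho_t(\sigma'/n)\to1$, and the eigenvalues of $V_{\mathrm{in}}+W_{2,\mathrm{in}}-\sigma'$ converge to $\Sine$. Part (i) follows from \eqref{e:inner} and Lemma \ref{l:poisson}.

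\subsection{Eigenvectors}

Apply Lemma \ref{l:local} with $W_1=W$. For $\mu_\alpha\in[0,K]$, it gives
\[
c_\alpha(i)^2\le\eta_*\Im G_{ii}(\mu_\alpha+\ii\eta_*)\lesssim\eta_*/K,
\]
which proves (ii). For (iii), put
\[
A_{ij}=\sum_{\mu_\alpha\in[0,K]}c_\alpha(i)^2c_\alpha(j)^2,\qquad p_j=\sum_iA_{ij}\le2K\,\Im G_{jj}(\ii K).
\]
We must show that $\sum_{i,j}f_if_j\E A_{ij}=o(K)$. Outside an event of negligible probability, $p_j\lesssim\varpi_B$ for $d_j\in B$, and $\sum_jp_j\lesssim K$.

Let $d_j,d_{j'}\in B$ and $d_i\notin B$. Exchanging the indices $j,j'$ in $D+W$ has the same effect on its law as exchanging $d_j$ and $d_{j'}$. This shifts the means of two diagonal entries by at most $K^{0.1}$. Where those entries are within $K^{0.6}$ of their means, the density changes by a factor $1+O(K^{-0.3})$. Hence $\E A_{ij}=(1+O(K^{-0.3}))\E A_{ij'}$, up to a negligible error.

So for $d_i\notin B$, we may replace each $f_j$ with $d_j\in B$ by the average of $f$ over $B$. For $d_i,d_j\in B$, we use $A_{ij}\le K^{-0.99}p_j$ instead. This gives
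\[
\Big|\sum_{i,j}f_if_j\E A_{ij}\Big|\lesssim\sum_B\varpi_B\Big|\sum_{d_j\in B}f_j\Big|+K^{0.7}+K^{-0.99}\sum_B\varpi_Bn_B^2 ,
\]
which is $o(K)$ by \eqref{e:blocks}. \qed

\section{The proof of Theorem \ref{t:main}}

Fix a realization of $F$ for which Proposition \ref{p:compare} holds for every $\mathbb I$, all rational $t_m$ and $z_l$, and a countable convergence determining family of test functions. Let $Z,Z'$ be independent Gaussian waves, and put
\[
\mathbf Z=(Z(t_1),\dots,Z(t_n),Z'(t_1),\dots,Z'(t_n)).
\]
Let $h$ be an even bounded Lipschitz function on $\R^{2n}$, and let $\chi\in C_c(\R)$ be nonnegative.

\subsection{Waves in the Gaussian model}

Take any sequence of regular energies $E_0$. Let $\omega^W_\alpha=(\phi(x_m)^Tc_\alpha)_{m\le2n}$, where $c_\alpha$ are the eigenvectors of $D+W$. We claim that
\begin{equation}\label{e:marks}
\E\sum_\alpha\chi(\mu_\alpha-KU)\,h(\omega_\alpha^W)\to\E h(\mathbf Z)\int\chi .
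\end{equation}
After averaging over $U$, it suffices to show that $\omega_\alpha^W$ converges in law to $\mathbf Z$, up to sign, for a typical eigenvalue $\mu_\alpha\in[0,K]$.

The law of $D+W$ is invariant under conjugation by diagonal sign matrices. So we may multiply the entries of $c_\alpha$ by independent random signs. These entries are uniformly small by Theorem \ref{t:gauss}(ii). By the central limit theorem for the signs, it remains to identify the limit of the covariances
\[
\sum_ic_\alpha(i)^2\varphi_i(x_m)\varphi_i(x_{m'}).
\]
Suppose that both points are attached to $x$, with displacements $t,t'$. Then
\[
\varphi_i(x_m)\varphi_i(x_{m'})=f_{t-t'}(\theta_i)+o(1)+o_i(x),
\]
where $o_i$ is a bounded combination of waves with frequencies $(\pm2\xi_i^1,0)$, $(0,\pm2\xi_i^2)$ and $(\pm2\xi_i^1,\pm2\xi_i^2)$. By separation, $\langle o_i,o_j\rangle=O(1/(\delta k))$ for $i\ne j$. So $\sum_ic_\alpha(i)^2o_i$ has mean square $O(\sum_ic_\alpha(i)^4)+o(1)=o(1)$. By Theorem \ref{t:gauss}(iii), the main term converges in probability to $\bar f_{t-t'}=J_0(|t-t'|)$.

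The same holds for two points attached to $x'$. If one point is attached to $x$ and the other to $x'$, then the products $\varphi_i(x_m)\varphi_i(x_{m'})$ are themselves nearly orthogonal, and the covariance tends to zero. This proves \eqref{e:marks}.

\subsection{Eigenvalues of the domain}

Let $E=E_0+KU$ and $\omega_\alpha=((P\psi_\alpha)(x_m))_{m\le2n}$. Define
\[
\Theta=\sum_\alpha\delta_{\lambda_\alpha-E},\qquad\Theta^P=\sum_\alpha\|P\psi_\alpha\|^2\delta_{\lambda_\alpha-E},\qquad\mathfrak m=\sum_\alpha\omega_\alpha\omega_\alpha^T\,\delta_{\lambda_\alpha-E}.
\]
The observables \eqref{e:obs} for $H_\Omega$ are the Poisson transforms of $\Theta^P$ and $\mathfrak m$. Weyl's law holds in $\Omega$ by Dirichlet bracketing, since $F$ is a compact null set. It shows that these transforms have bounded mean at $\ii$, and that $\E\Theta(\chi)\to\int\chi$.

By Proposition \ref{p:compare} and Lemma \ref{l:poisson}, the pair $(\Theta^P,\mathfrak m)$ has the same subsequential limits as its counterpart in the Gaussian model. In particular, $\Theta^P$ converges to $\Sine$ by Theorem \ref{t:gauss}(i). Fatou's lemma gives $\liminf\E\Theta^P(\chi)\ge\int\chi$. As $\Theta^P\le\Theta$, we deduce that
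\begin{equation}\label{e:mass}
\E\sum_\alpha\chi(\lambda_\alpha-E)\,\|\psi_\alpha-P\psi_\alpha\|^2\to0 .
\end{equation}
Hence $\Theta$ converges to $\Sine$. The means converge too, so $\Theta(\chi)$ is uniformly integrable.

The law of $E$ is within $o(1)$ in total variation of the uniform law on $\Lambda\mathbb I$. Up to an arbitrarily small proportion, $[0,T]$ is a disjoint union of boundedly many such intervals, with $\mathbb I$ from a fixed finite family. This proves convergence of the point process in Theorem \ref{t:main}.

For the gaps, let $h_1$ be bounded and continuous. The sum $\sum_\alpha\chi(\lambda_\alpha-E)h_1(\lambda_{\alpha+1}-\lambda_\alpha)$ is a function of $\Theta$ that is continuous at almost every realization of $\Sine$. It is uniformly integrable, so its mean converges. This is the claim on the gap distribution.

\subsection{Eigenfunctions of the domain}

Since $\Sine$ is simple, each of its atoms is approximated by exactly one atom of $\Theta$. Along a subsequence where $(\Theta,\mathfrak m)$ converges, the corresponding matrices $\omega_\alpha\omega_\alpha^T$ converge as well. As $h$ is even, $h(\omega)$ is a continuous function of $\omega\omega^T$. So $\sum_\alpha\chi(\lambda_\alpha-E)h(\omega_\alpha)$ has the same subsequential limits in law as the sum in \eqref{e:marks}. Both sums are uniformly integrable, so their means have the same limit.

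By \eqref{e:mass}, we may replace $P\psi_\alpha$ by $\psi_\alpha$, extended by zero. We may also replace $\sqrt{E_0}$ by $\sqrt{\lambda_\alpha}$ in the displacements, and ignore points within $O(1/k)$ of $\partial R$. Indeed, for regular $E_0$, the function $P\psi_\alpha$ is $O(\sqrt L)$ and its gradient is $O(k\sqrt L)$. Writing $\psi_{\alpha,x}=(\psi_\alpha(x+t_m/\sqrt{\lambda_\alpha}))_{m\le n}$, we conclude that
\[
\frac1{|\Lambda\mathbb I|}\sum_{\lambda_\alpha\in\Lambda\mathbb I}\E_{x,x'}h(\psi_{\alpha,x},\psi_{\alpha,x'})\to\E h(\mathbf Z).
\]
Let $h_0$ be a bounded Lipschitz function on $\R^n$ that is either even or odd. Put $\bar h_0=\E h_0(Z(t_1),\dots,Z(t_n))$. In both cases, $h(\omega,\omega')=(h_0(\omega)-\bar h_0)(h_0(\omega')-\bar h_0)$ is even and $\E h(\mathbf Z)=0$. Therefore
\[
\frac1\Lambda\sum_{\Lambda\le\lambda_\alpha\le2\Lambda}\big(\E_xh_0(\psi_{\alpha,x})-\bar h_0\big)^2\to0 .
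\]
Every function is the sum of an even and an odd one. A diagonal argument over countably many $h_0$ and $t_m$ now gives a set of density one along which all finite dimensional distributions at rational points converge.

Finally, fix a disc in the rescaled variable. With probability tending to one, its image lies in $\Omega$. There the rescaled eigenfunction solves $\Delta f+f=0$, and its mean square at each point is at most one. Interior elliptic estimates give tightness in $C^p$ on smaller discs, for every $p$. This completes the proof. \qed

\appendix
\section{The proofs of two technical statements}

\subsection{The proof of Lemma \ref{l:close}}

For $i\ne j$, we have $E_i-E_j=\pi^2a^{-2}(u+\varrho v)$, where $u=m^2-m'^2$ and $v=n^2-n'^2$ are not both zero. All four integers are $O(\sqrt T)$. Averaging over $a$ gives
\[
\E_a\frac1{1+|E_i-E_j|}\lesssim\frac{\log T}{|u|+|v|}.
\]
By symmetry, we may consider only pairs with $|m-m'|\lesssim h$. There are $O(h\sqrt T)$ choices of $(m,m')$, and $\sum_{n\ne n'}|n^2-n'^2|^{-1}\lesssim\log^2T$. So the terms with $n\ne n'$ have total mean $O(h\sqrt T\log^3T)$. For the terms with $n=n'$, sum $|u|^{-1}$ instead, which gives $O(\sqrt T\log^3T)$.

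By Markov's inequality, the sum in the lemma exceeds $h\sqrt T\log^6T$ on a set of $a$ of measure $O(\log^{-3}T)$. This is summable over dyadic $T$ and dyadic $h\lesssim\sqrt T$. Borel--Cantelli and monotonicity in $T$ and $h$ finish the proof. \qed

\subsection{The proof of Lemma \ref{l:pins}}

A pin $u$ of length $n$ satisfies $\tau q^{n-1}\le\log(k/\varepsilon)\le\tau q^{n+1/2}$. So $q^n\asymp\ell$ and $2^n\asymp\ell^\beta$. Every ray contains exactly one pin, so $\sum_u2^{-|u|}=1$ and $M\asymp\ell^\beta$.

Since $q^{5/2}>2$ and $r_u\le1/k$, the descendants of $u$ three generations later have scales at most $1/\Lambda$. So eight discs of radius $2/\Lambda$ cover $F_u$. Each has capacity $O(1/\ell)$, and subadditivity gives $s_u\lesssim1/\ell$.

For the lower bound, put the fair coin tossing measure on $F_u$. Two independent rays split $p$ generations after $u$ with probability $2^{-p-1}$. Their endpoints are then at distance at least $\frac12\exp(-\tau q^{n+p+1/2})$. So this measure has energy $O(\sum_p2^{-p}q^p\ell)$, which is $O(\ell)$ as $q<2$. Hence $s_u\gtrsim1/\ell$.

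A word $g$ is the parent of twins exactly when $\varepsilon/k<r_g<1/(\varepsilon k)$. This confines $\log(1/r_g)$ to an interval of length $O(\log\ell)$ around $\ell/2$. Only $O(\ell^\beta)$ words can qualify, and they do so independently, each with probability $O(\log\ell/\ell)$. The expected number of twins is thus $O(\ell^{1.005}\log\ell)$, and Chernoff's bound gives the last claim. \qed

\end{document}
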